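\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\x}{\times}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Calder\'on problem for nonlinear equations]{The Calder\'on Inverse Problem for Nonlinear Elliptic Equations in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact oriented surface with boundary, we show that the Dirichlet-to-Neumann map of an arbitrary smooth fully nonlinear second order elliptic equation, given near a nondegenerate solution, determines the equation near that solution exactly up to a contact transformation. We deduce that on a planar domain, the Dirichlet-to-Neumann map of a uniformly elliptic anisotropic equation $\dv A(x,u,\nabla u)=0$ determines $A$ up to a change of variables fixing the boundary. This last statement becomes false if only boundary values of bounded size are used.
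\end{abstract}

\maketitle

\section{Introduction}

Calder\'on \cite{Ca} asked whether the coefficients of an elliptic equation can be found from the Cauchy data of its solutions. For linear equations with smooth real coefficients in dimension $2$, the answer is well understood. Conductivities are determined up to a change of variables \cite{Sy,Na,ALP}. Bukhgeim \cite{Bu} recovered general potentials by means of solutions whose phase is a holomorphic function with a nondegenerate critical point, and Guillarmou--Tzou \cite{GT1} carried this out on Riemann surfaces. First order terms and unknown conformal structures are treated in \cite{GT2,IUY,CLT}. In higher dimension, a solution of the smooth anisotropic problem has been announced in \cite{Op}.\\

For nonlinear equations, the most studied model is the conductivity equation
\begin{equation}\label{cond}
\dv A(x,u,\nabla u)=0 \ \textrm{ in }\Omega\subset\rr^2,\qquad \Lambda_A:u|_{\pl\Omega}\mapsto A(x,u,\nabla u)\cdot\nu|_{\pl\Omega},
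\end{equation}
where $\nu$ is the outer normal. If $\phi$ is a diffeomorphism of $\bar\Omega$ equal to the identity on $\pl\Omega$, then $\Lambda_{\phi_*A}=\Lambda_A$, where
\[(\phi_*A)(\phi(x),t,q):=(\det d\phi(x))^{-1}\,d\phi(x)\,A\big(x,t,d\phi(x)^Tq\big).\]
Whether this is the only obstruction is one of the conjectures discussed by Sun \cite{Su}. Using Isakov's linearization method \cite{Is}, Sun--Uhlmann \cite{SU} proved it for $A=\gamma(x,u)\nabla u$. When $A$ is nonlinear in the gradient, the results we know of assume more structure. Quadratic nonlinearities are studied in \cite{HS,KN}. For isotropic conductivities, higher order linearization gives the Taylor series in the gradient variable; see \cite{LW,WZ}, and \cite{CFKKU} in higher dimension.

A second and broader question is what the Cauchy data determine for a general equation $F(x,u,du,\nabla^2u)=0$. It has been answered for particular families, such as semilinear equations \cite{IN}, the Monge--Amp\`ere equation \cite{LL}, and the minimal surface equation of an unknown metric \cite{ABN,CLT,CLLT}. To our knowledge, even the gauge group of the general problem had not been identified.\\

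We answer both questions, beginning with the second. Let $M$ be a smooth compact connected oriented surface with nonempty boundary. We write $J^kM$ for the bundle of $k$-jets of real functions and $(x,t,p)$ for the points of $J^1M$. A \emph{contact diffeomorphism} is a diffeomorphism between open subsets of $J^1M$ which preserves the kernel of $\theta:=dt-p\cdot dx$. A $2$-jet $j^2u(x)$ can be identified with the tangent plane to the Legendrian surface $j^1u(M)$ at $j^1u(x)$. Thus a contact diffeomorphism acts on those $2$-jets whose image plane is still a graph over $M$; this action is its \emph{prolongation}.

Let $F$ be a smooth real function on an open subset of $J^2M$. We call a solution $u\in C^\infty(M)$ of $F(j^2u)=0$ \emph{admissible} if the linearized operator at $u$ is elliptic and has trivial Dirichlet kernel. For $f$ close to $u|_{\pl M}$ in $C^\infty(\pl M)$, the implicit function theorem gives a unique solution $u^f$ close to $u$ with boundary value $f$. It is admissible and depends smoothly on $f$. A \emph{measurement} is a smooth function $N$ on $J^1M|_{\pl M}$ such that the vector $\pl_pN$ points strictly outward, for instance a normal derivative or the flux in \eqref{cond}. The Dirichlet-to-Neumann map is $\Lambda(f):=N(j^1u^f|_{\pl M})$.

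\begin{theorem}\label{main}
For $j=1,2$, let $u_j$ be an admissible solution of $F_j=0$ and let $N_j$ be a measurement. Assume that $u_1=u_2=f_0$ on $\pl M$. The following are equivalent.

\emph{(i)} $\Lambda_1(f)=\Lambda_2(f)$ for all $f$ in a neighbourhood of $f_0$ in $C^\infty(\pl M)$.

\emph{(ii)} There is a contact diffeomorphism $\Psi$ between neighbourhoods of $j^1u_1(M)$ and $j^1u_2(M)$, mapping the first of these surfaces onto the second, with two properties. Its prolongation maps $\{F_1=0\}$ near $j^2u_1(M)$ onto $\{F_2=0\}$ near $j^2u_2(M)$. Over $\pl M$, it preserves $x$ and $t$ and satisfies $N_2\circ\Psi=N_1$.
\end{theorem}

No structure is imposed on the equations, and they are not assumed to agree near the boundary. In general $\Psi$ mixes the position with the gradient. For \eqref{cond}, we can exclude this by using large solutions. Let $A\in C^\infty(\rr^2\x\rr\x\rr^2;\rr^2)$ satisfy, for some $\lambda>0$ and all $\xi\in\rr^2$,
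\begin{equation}\label{struct}
A(x,t,0)=0,\quad (\pl_pA)\xi\cdot\xi\geq\lambda|\xi|^2,\quad |\pl_pA|\leq\lambda^{-1},\quad |\pl_xA|+|\pl_tA|\leq\lambda^{-1}|p|.
\end{equation}
The matrix $\pl_pA$ need not be symmetric. Under \eqref{struct}, $\Lambda_A$ is defined on all of $C^\infty(\pl\Omega)$.

\begin{theorem}\label{global}
Let $\Omega\subset\rr^2$ be a smooth bounded connected open set and let $A_1,A_2$ satisfy \eqref{struct}. If $\Lambda_{A_1}=\Lambda_{A_2}$, then $A_2=\phi_*A_1$ on $\bar\Omega\x\rr\x\rr^2$ for a diffeomorphism $\phi$ of $\bar\Omega$ equal to the identity on $\pl\Omega$.
\end{theorem}

If $A_j=\gamma_j(x,t,p)p$ with $\gamma_j$ scalar, then differentiating at $p=0$ shows that $\phi$ is conformal, hence the identity. This gives uniqueness for all values of the gradient, with no analyticity assumption.

\begin{coro}
If moreover $A_1,A_2$ are isotropic, then $\gamma_1=\gamma_2$ on $\bar\Omega\x\rr\x\rr^2$.
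\end{coro}

Large boundary values are needed in Theorem \ref{global}. In particular it cannot be proved by linearizing at the zero solution, to whatever order.

\begin{theorem}\label{counter}
Let $\Omega$ be as above, $A_1(x,t,p)=p$ and $R>0$. There is $A_2$ satisfying \eqref{struct}, independent of $t$ and equal to $A_1$ for $x$ near $\pl\Omega$, such that $\Lambda_{A_1}f=\Lambda_{A_2}f$ whenever $\|f\|_{C^3(\pl\Omega)}\leq R$, but which is not of the form $\phi_*A_1$ on any neighbourhood of $\{p=0\}$.
\end{theorem}

The method starts from the idea of \cite{Bu,GT1}. Each solution $u^f$ makes $M$ a Riemann surface, through the principal symbol of the linearized equation. Complex geometric optics with holomorphic Morse phases, followed by stationary phase, identify the two linearized equations up to a diffeomorphism $\phi_f$ and a gauge. This linear step combines arguments of \cite{Bu,GT1,GT2,CLT}. We claim no novelty for it, but we prove it in the form that we need.

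The difficulty is that $\phi_f$ depends on $f$. Our main observation is that the linearized solutions are the components of the pull-back of $\theta$ to the space of pairs $(f,x)$. This forces $\phi_f(x)$ to depend locally only on the $1$-jet of $u_1^f$ at $x$. For \eqref{cond}, we then show that the dependence on the gradient is quasiregular, and Liouville's theorem removes it.

\section{Holomorphic Morse Functions and Elliptic Operators}

\subsection{Morse functions}
Let $S$ be a connected open Riemann surface. We use the following classical facts.
\begin{itemize}
\item The $\db$ equation is solvable on $S$, and the values of a holomorphic function can be prescribed on a closed discrete set \cite{Fo}.
\item There is a holomorphic function $\zeta$ on $S$ with $d\zeta\neq0$ everywhere \cite{GN}.
\item Every $\cc$-algebra isomorphism between the algebras of holomorphic functions of two such surfaces is induced by a biholomorphism \cite{Ro}.
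\end{itemize}
We fix $\zeta$, write $\pl=\pl/\pl\zeta$ and $\db=\pl/\pl\bar\zeta$, and use the metric $|d\zeta|^2$.

\begin{lemma}\label{morse}
For each $z\in S$, the function $(\zeta-\zeta(z))^2$ is Morse and has a critical point at $z$. There is a holomorphic function $a$ with $a(z)=1$ which vanishes at its other critical points. Moreover, every holomorphic function on $S$ is a sum of two holomorphic Morse functions.
\end{lemma}
\begin{proof}
The critical set is the discrete set $\zeta^{-1}(\zeta(z))$, and the second derivative is $2$. This gives the first two claims. For the last, write $\Phi=(\Phi-c\zeta)+c\zeta$ with $c\neq0$ a regular value of $\pl\Phi$.
\end{proof}

\subsection{Reduction to a first order system}\label{reduction}
Let $L$ be a real second order elliptic operator on $S$ whose principal symbol defines the conformal structure. After multiplication by a nonvanishing function,
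\[L=\pl\db+\beta\pl+\bar\beta\db+c=(\pl+\bar\beta)(\db+\beta)+Q,\qquad Q:=c-\pl\beta-|\beta|^2.\]
Choose a nonvanishing solution $G$ of $\db G+\beta G=0$, and set $V:=\bar G/G$ and $V':=-Q/V$. Then $v=GU$ solves $Lv=0$ if and only if $U$ and $W:=V^{-1}\db U$ solve
\begin{equation}\label{dirac}
\db U=VW,\qquad \pl W=V'U.
\end{equation}
On compact sets, $|U|+|W|$ is comparable to $|v|+|\db v|$.

\subsection{Jets of solutions}
\begin{lemma}\label{jets}
Let $L$ be a real second order elliptic operator with smooth coefficients on $M$, and let $x\neq x'$ be points of $M$. Every $2$-jet at $x$ annihilated by $L$ is the jet of a solution $v\in C^\infty(M)$ of $Lv=0$. The values $v(x),v(x')$ of a solution can also be prescribed arbitrarily.
\end{lemma}
\begin{proof}
Extend $L$ to an open connected surface containing $M$. Local solutions with the required jets exist in small disjoint discs around $x$ and $x'$. Since the transpose of $L$ has unique continuation, the Lax--Malgrange theorem \cite{Ma} approximates them, in $C^\infty$ on smaller discs, by global solutions. A dense subspace of a finite dimensional space is the whole space.
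\end{proof}

\section{Carleman Estimate and Complex Geometric Optics}

In this section $\mc{O}$ is a relatively compact domain of $S$ with smooth boundary, and $V,V'$ are arbitrary smooth functions on $S$. The first estimate uses the convexification of the weight, as in \cite{GT1}.

\begin{lemma}\label{carleman}
There is $C>0$ such that for all real harmonic functions $\varphi$ on $\mc{O}$ and all $U,W\in C_0^\infty(\mc{O})$,
\[\|e^{-\varphi}(U,W)\|_{L^2}\leq C\|e^{-\varphi}(\db U-VW,\ \pl W-V'U)\|_{L^2}.\]
\end{lemma}
\begin{proof}
Let $\omega=-\varphi+\tau|\zeta|^2$ and $w=e^{\omega}U$. Integration by parts gives
\[\|e^{\omega}\db U\|^2=\|(\pl+\pl\omega)w\|^2+2\int(\pl\db\omega)|w|^2\geq2\tau\|e^{\omega}U\|^2.\]
By conjugation, the same inequality holds for $\pl W$. Fix $\tau$ large enough to absorb $V$ and $V'$. The factor $e^{\tau|\zeta|^2}$ is then bounded above and below on $\mc{O}$.
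\end{proof}

\begin{lemma}\label{osc}
Let $\Phi$ be a holomorphic Morse function on $S$, with imaginary part $\psi$, and let $\eps>0$. For $h\in(0,1)$, $u\in H^1(\mc{O})$ and $v\in H_0^1(\mc{O})$,
\[\Big|\int e^{\pm2i\psi/h}uv\Big|\leq C_\eps h^{1-\eps}\|u\|_{H^1}\|v\|_{H^1}.\]
\end{lemma}
\begin{proof}
The product $g=uv$ is bounded in $W_0^{1,s}$ for every $s<2$, and in $L^k$ for every $k<\infty$, by $C\|u\|_{H^1}\|v\|_{H^1}$. Let $d$ be the minimum of $1$ and the distance to the critical set, so that $|\pl\Phi|\geq d/C$ on $\mc{O}$. Split the integral with a cutoff at the scale $d\sim h^{1/2}$. The inner part is $O(h^{1-1/k}\|g\|_{L^k})$. In the outer part, use $e^{\pm2i\psi/h}=\pm h(\pl\Phi)^{-1}\pl e^{\pm2i\psi/h}$ and integrate by parts. This gives the bound
\[Ch\int_{d\geq h^{1/2}}\Big(\frac{|dg|}{d}+\frac{|g|}{d^2}\Big).\]
We conclude by H\"older's inequality, with $s$ close to $2$ and $k$ large.
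\end{proof}

\begin{proposition}\label{cgo}
Let $\Phi$ be as above and let $a$ be holomorphic on $S$. For small $h>0$, the system \eqref{dirac} has solutions on $\mc{O}$ of each of the forms
\[(U,W)=\big(e^{\Phi/h}(a+r_1),\ e^{\bar\Phi/h}r_2\big),\qquad (U,W)=\big(e^{\Phi/h}r_2,\ e^{\bar\Phi/h}(\bar a+r_1)\big),\]
with $\|r_1\|_{H^1}+\|r_2\|_{L^2}=O(h^{1-\eps})$ for all $\eps>0$.
\end{proposition}
\begin{proof}
Let $\mc{G}$ be the Dirichlet inverse of $\pl\db$ on $\mc{O}$. Then $\mc{R}=\pl\mc{G}$ and $\bar{\mc{R}}=\db\mc{G}$ are right inverses of $\db$ and $\pl$, bounded from $L^2$ to $H^1$ and from $H^{-1}$ to $L^2$. For the first form it suffices to solve
\[r_2=\bar{\mc{R}}\big(e^{2i\psi/h}V'(a+r_1)\big),\qquad r_1=\mc{R}\big(e^{-2i\psi/h}Vr_2\big).\]
By Lemma \ref{osc}, $\bar{\mc{R}}e^{2i\psi/h}V':H^1\to L^2$ has norm $O(h^{1-\eps})$, while $\mc{R}e^{-2i\psi/h}V:L^2\to H^1$ is uniformly bounded. A Neumann series gives the result. For the second form, exchange the two equations.
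\end{proof}

\section{Recovering the Linearized Operator}

\begin{proposition}\label{linear}
For $j=1,2$, let $L_j$ be a real second order elliptic operator with smooth coefficients on $M$ and trivial Dirichlet kernel. Let $B_j$ be a real first order boundary operator with smooth coefficients, whose vector field points strictly outward. Assume that $B_1v_1=B_2v_2$ whenever $L_jv_j=0$ and $v_1=v_2$ on $\pl M$. Then there are a diffeomorphism $\phi$ of $M$ and a smooth function $m>0$, with $\phi={\rm Id}$ and $m=1$ on $\pl M$, such that
\[v_2\circ\phi=m\,v_1\]
for all such pairs $(v_1,v_2)$.
\end{proposition}
By Lemma \ref{jets}, $\phi$ and $m$ are unique. The proof takes up this section.

\subsection{Attaching a collar}
Let $y$ be a parameter on $\pl M$. For each $j$, choose positively oriented boundary coordinates $(y,\rho)$, $\rho\leq0$, such that $y+i\rho$ is holomorphic for the conformal structure of $L_j$ to infinite order at $\rho=0$. We may multiply $L_j$ by a nonvanishing function and conjugate it by a positive function equal to $1$ on $\pl M$. In this way we arrange that
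\[L_j=\pl_\rho^2+\pl_y^2+b_j\pl_y+c_j,\qquad B_j=\alpha_j\pl_\rho+\alpha_j'\pl_y+\kappa_j,\quad\alpha_j>0,\]
where the first identity holds modulo coefficients vanishing to infinite order at $\rho=0$.

The map $\mc{N}_j:v_j|_{\pl M}\mapsto\pl_\rho v_j|_{\pl M}$ is a classical pseudodifferential operator. As in \cite{LU}, its symbol is computed from the Riccati equation $\pl_\rho\mc{N}+\mc{N}^2=-\pl_y^2-b\pl_y-c$. The terms of order $1$, $0$ and $-k$, for $k\geq1$, are
\[|\xi|,\qquad -\tfrac i2b\sgn\xi,\qquad (-2|\xi|)^{-k}\big(-\tfrac i2\pl_\rho^kb\,\sgn\xi+\pl_\rho^{k-1}c+\dots\big).\]
The dots involve only $\pl_\rho^lb$ for $l<k$, $\pl_\rho^lc$ for $l<k-1$, and their $y$-derivatives. By assumption, $\alpha_j\mc{N}_j+\alpha_j'\pl_y+\kappa_j$ is independent of $j$. Separating real and imaginary parts at each order, we find that $\alpha_j,\alpha_j',\kappa_j$ and the Taylor series of $b_j,c_j$ at $\rho=0$ are independent of $j$. Hence $\mc{N}_1=\mc{N}_2$.

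Using these two coordinate systems, attach $\mc{C}=\pl M\x[0,\infty)$ to $M$. We obtain open Riemann surfaces $S_1,S_2$ with a common end $\mc{C}$, and smooth extensions of $L_1,L_2$ which agree on $\mc{C}$. Let $\mc{O}_T=M\cup\{0\leq\rho<T\}$, in either surface. Since $\mc{N}_1=\mc{N}_2$, every solution $v_1$ of $L_1v_1=0$ on $\mc{O}_3\subset S_1$ has a \emph{partner}, that is, a solution $v_2$ of $L_2v_2=0$ on $\mc{O}_3\subset S_2$ equal to $v_1$ on $\mc{C}\cap\mc{O}_3$. We use the notation of Subsection \ref{reduction} with an index $j$.

\subsection{The conformal structure}
The use of Carleman estimates in this step is due to \cite{CLT}, and that of function algebras to \cite{Be}. Let $\Phi$ be holomorphic and Morse on $S_1$. Take the first solution of Proposition \ref{cgo} on $\mc{O}_3$ with $a=1$, and its partner. On $\mc{C}\cap\mc{O}_3$ we have
\begin{equation}\label{collar}
U_2=(G_1/G_2)e^{\Phi/h}(1+r_1),\qquad \|e^{-\re\Phi/h}(U_2,W_2)\|_{L^2(\mc{C}\cap\mc{O}_3)}=O(1).
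\end{equation}
Let $\varphi$ be the harmonic function on $\mc{O}_2\subset S_2$ with boundary value $\re\Phi$. Given $\delta>0$, choose $\chi\in C_0^\infty(\mc{O}_2)$ equal to $1$ on $\mc{O}_{2-\delta}$, with $d\chi$ supported in the part of $\mc{C}$ where $\re\Phi<\varphi+\delta$. Lemma \ref{carleman} with the weight $\varphi/h$ gives
\[\|e^{-\varphi/h}\chi U_2\|_{L^2}\leq C_\delta e^{\delta/h}.\]
Since $r_1\to0$ in $L^2$, the first formula in \eqref{collar} implies $\re\Phi\leq\varphi+\delta$ on $\mc{C}\cap\mc{O}_{2-\delta}$. Let $\delta\to0$, and repeat the argument with $-\Phi$ and $\pm i\Phi$. We find that $\Phi|_{\mc{C}}$ extends harmonically to $S_2$. The extension is holomorphic on $\mc{C}$, hence everywhere.

By Lemma \ref{morse} and symmetry, the holomorphic functions on $S_1$ and on $S_2$ have the same restrictions to $\mc{C}$. The resulting algebra isomorphism is induced by a biholomorphism $\phi:S_1\to S_2$. It is the identity on $\mc{C}$, because holomorphic functions separate points, so it restricts to a diffeomorphism of $M$. We identify $S_1=S_2=S$ by $\phi$ and use the same $\zeta$ for both operators.

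\subsection{The gauge}
Take $\Phi=\zeta$ in \eqref{collar}, and write $(U_2,W_2)=(e^{\Phi/h}X,e^{\bar\Phi/h}Y)$. Lemma \ref{carleman}, with the weight $\re\Phi/h$ and a cutoff, shows that $X$ and $Y$ are bounded in $L^2(\mc{O}_2)$. They satisfy
\[\db X=e^{-2i\psi/h}V_2Y,\qquad\pl Y=e^{2i\psi/h}V_2'X.\]
The second equation shows that $Y$ is bounded in $H^1_{\rm loc}$. By Lemma \ref{osc}, the first then gives $\db X\to0$ in distributions. A weak limit of $X$ is therefore holomorphic on $\mc{O}_2$, and it equals $G_1/G_2$ on $\mc{C}\cap\mc{O}_2$.

Since $\beta_1=\beta_2$ on $\mc{C}$, the function $G_1/G_2$ is holomorphic on all of $\mc{C}$. Thus it extends holomorphically from $\mc{C}$ to $S$. By symmetry so does its inverse, and the extension has no zero. Multiplying $G_2$ by it, we may assume that $G_1=G_2$ on $\mc{C}$. Then $V_1-V_2$ and $V_1'-V_2'$ are supported in $M$, and so are $U_1-U_2$ and $W_1-W_2$ for partners.

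\subsection{Stationary phase}
The differences $U_1-U_2$ and $W_1-W_2$ solve the second system with right hand sides $(V_1-V_2)W_1$ and $(V_1'-V_2')U_1$. Hence
\begin{equation}\label{ident}
\int(V_1-V_2)W_1U^*+(V_1'-V_2')U_1W^*=0
\end{equation}
whenever $\db U^*=-V_2'W^*$ and $\pl W^*=-V_2U^*$ on $\mc{O}_3$. Let $z\in M$, and take $\Phi=(\zeta-\zeta(z))^2$ and $a$ as in Lemma \ref{morse}. Proposition \ref{cgo} provides
\[(U_1,W_1)=\big(e^{\Phi/h}(a+r_1),\,e^{\bar\Phi/h}r_2\big),\qquad(U^*,W^*)=\big(e^{-\Phi/h}r_2^*,\,e^{-\bar\Phi/h}(\bar a+r_1^*)\big).\]
The first term in \eqref{ident} is $O(h^{2-2\eps})$. By Lemma \ref{osc}, so are the parts of the second term which contain $r_1$ or $r_1^*$. Therefore
\[\int e^{2i\psi/h}(V_1'-V_2')|a|^2=O(h^{2-2\eps}).\]
By stationary phase, the left side equals $\frac{\pi h}{2}(V_1'-V_2')(z)+O(h^2)$. Thus $V_1'=V_2'$. Using the other form of solution for both systems gives $V_1=V_2$.

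The identity $V_1=V_2$ says that $m=G_2/G_1$ is real. It does not vanish and equals $1$ on $\mc{C}$, so it is positive. Since the two systems coincide, multiplication by $m$ sends solutions of $L_1$ on $M$ to solutions of $L_2$ with the same boundary values. Undoing the initial conjugations proves Proposition \ref{linear}.\qed

\section{Recovering the Nonlinear Equation}

\noindent{\bf Proof of Theorem \ref{main}.} Assume (ii). For $f$ near $f_0$, the surface $\Psi(j^1u_1^f(M))$ is Legendrian and close to $j^1u_2(M)$, with boundary over $\pl M$. It is therefore the $1$-jet of a function close to $u_2$. This function solves $F_2=0$ and has boundary value $f$, so
\begin{equation}\label{leaves}
\Psi(j^1u_1^f(M))=j^1u_2^f(M).
\end{equation}
Since $N_2\circ\Psi=N_1$, we obtain (i).

Assume now (i). Differentiate it at any $f$ near $f_0$. Proposition \ref{linear} applies to the linearized equations and measurements at $u_1^f$ and $u_2^f$, and gives a unique pair $(\phi_f,m_f)$.

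Let $(f_s)$ be a smooth family through $f_0$, with $s$ in a small ball $\mc{B}\subset\rr^K$. Write $u_j^s,\phi_s,m_s$ for the objects attached to $f_s$, and let $v_j^i=\pl_{s_i}u_j^s$. These functions solve the linearized equations, and
\begin{equation}\label{match}
v_2^i(s,\phi_s(x))=m_s(x)\,v_1^i(s,x).
\end{equation}
Call the family \emph{rich} if the following hold for $s=0$ and $j=1,2$:
\begin{itemize}
\item at each point of $M$, the $2$-jets of the $v_j^i$ span the five dimensional space of jets annihilated by the linearized operator;
\item the map $[v_j^1:\dots:v_j^K]$ embeds $M$ in projective space.
\end{itemize}
Both conditions persist for small $s$. By Lemma \ref{jets} and compactness, there is a rich family of the form $f_0+\sum s_if^i$. Any family becomes rich when the parameters of this one are added.

Fix a rich family. By \eqref{match}, the two embeddings $(s,x)\mapsto(s,[v_j^1:\dots:v_j^K])$ have the same image and differ by $(s,x)\mapsto(s,\phi_s(x))$. Hence $\phi_s(x)$ and $m_s(x)$ are smooth in $(s,x)$. This use of solutions as coordinates is in the spirit of \cite{LLS}. Define $\pi_1,\pi_2:\mc{B}\x M\to J^1M$ by
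\[\pi_1(s,x)=j^1u_1^s(x),\qquad\pi_2(s,x)=j^1u_2^s(\phi_s(x)).\]
By richness these maps are submersions, and so are their restrictions $\mc{B}\x\pl M\to J^1M|_{\pl M}$. The form $\theta$ vanishes on $1$-jets of functions, so
\[\pi_1^*\theta=\sum_iv_1^i(s,x)\,ds_i,\qquad\pi_2^*\theta=\sum_iv_2^i(s,\phi_s(x))\,ds_i=m_s\,\pi_1^*\theta.\]
The two forms thus have the same kernel $\mc{H}$. Since $d\theta$ is nondegenerate on $\ker\theta$ and $\pi_j$ is a submersion, we have Cartan's description of its fibres as Cauchy characteristics:
\[\ker d\pi_j=\{\xi\in\mc{H}\,;\ d(\pi_j^*\theta)(\xi,\eta)=0\ \textrm{ for all }\eta\in\mc{H}\}.\]
The right side does not change when $\pi_j^*\theta$ is multiplied by a nonvanishing function. Consequently $\ker d\pi_1=\ker d\pi_2$.

Near each point $(0,x)$ we can therefore write $\pi_2=\Psi_x\circ\pi_1$, for a unique germ $\Psi_x$ at $j^1u_1(x)$. A representative of $\Psi_x$ also represents $\Psi_{x'}$ for $x'$ near $x$. Since $j^1u_1(M)$ is a compact embedded surface, these germs glue to a smooth map $\Psi$ defined near it, and
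\begin{equation}\label{formula}
\Psi(j^1u_1^s(x))=j^1u_2^s(\phi_s(x))\qquad\textrm{for }x\in M\textrm{ and small }s.
\end{equation}
Enlarging the family does not change the germ of $\Psi$ along $j^1u_1(M)$. Thus \eqref{formula} holds, with the same $\Psi$, for every smooth finite dimensional family through $f_0$.

The form $\Psi^*\theta$ is a nonvanishing multiple of $\theta$, so $d\Psi$ is invertible. Over $\pl M$, \eqref{formula} and (i) show that $\Psi$ preserves $x,t$ and that $N_2\circ\Psi=N_1$. As $\Psi$ maps $j^1u_1(M)$ bijectively to $j^1u_2(M)$, it is a contact diffeomorphism between neighbourhoods of these surfaces.

Finally, by \eqref{formula}, its prolongation sends $j^2u_1^s(x)$ to $j^2u_2^s(\phi_s(x))$. By richness, $(s,x)\mapsto j^2u_j^s(x)$ is a submersion into the seven dimensional hypersurface $\{F_j=0\}$. These jets therefore fill a neighbourhood of $j^2u_j(M)$ in it. This proves (ii).\qed

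\section{Nonlinear Conductivities}

Let $A$ satisfy \eqref{struct}. By \cite[Ch.~4]{LaU}, the Dirichlet problem for \eqref{cond} with smooth data has a smooth solution. Moreover, bounded solutions satisfy interior gradient estimates which depend only on $\lambda$, their supremum and the distance to the boundary.

Linearized solutions, and differences of two solutions, satisfy an equation
\begin{equation}\label{lincond}
\dv(\sigma\nabla v+bv)=0
\end{equation}
with smooth coefficients. The transposed operator $\dv(\sigma^T\nabla\,\cdot)-b\cdot\nabla$ has no term of order zero. Hence \eqref{lincond} has a positive solution and obeys the comparison principle on every subdomain. In particular, solutions of \eqref{cond} are unique and admissible. Constants are solutions.

\subsection{A complete family of solutions}
Let $D$ be an open disc containing $\bar\Omega$. For $c=(c_0,c')\in\rr\x\rr^2$, let $u^c$ be the solution in $D$ with boundary value $c_0+c'\cdot x$. It depends smoothly on $c$.

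\begin{lemma}\label{complete}
For each $x_0\in D$, the map $c\mapsto(u^c(x_0),\nabla u^c(x_0))$ is a diffeomorphism of $\rr^3$.
\end{lemma}
\begin{proof}
We first use Rad\'o's argument, as in \cite{AN}. Let $v\not\equiv0$ solve \eqref{lincond} in $D$ with affine boundary values. If $v$ and $\nabla v$ vanished at the same interior point, then by \cite{HW} at least four sectors of alternating sign would meet there. Each nodal domain reaches $\pl D$, by the comparison principle. So $v$ would change sign at least four times on $\pl D$, which is impossible. It follows that our map is a local diffeomorphism, and it remains to show that it is proper.

Suppose $c'\neq0$. The same argument, applied to $u^c$ minus a constant, shows that $u^c$ has no critical point in $D$. By the maximum principle, each of its level sets in $D$ is a single arc. Let $u^*$ be a stream function, defined by $\nabla u^*=A(x,u^c,\nabla u^c)^\perp$, where $(p_1,p_2)^\perp=(-p_2,p_1)$. By \eqref{struct}, $A\cdot p\geq\lambda|p|^2$ and $|A|\leq\lambda^{-1}|p|$. So $u^*$ is strictly monotone on each level arc, and $u^c+iu^*$ is a $K$-quasiconformal embedding of $D$, with $K$ depending only on $\lambda$. We use below the compactness theorems for such maps; see \cite{AIM}.

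Assume that $|c_n|\to\infty$ while the $1$-jets of $u_n=u^{c_n}$ at $x_0$ stay bounded. We pass to subsequences without comment. The maximum principle gives $|c_n'|\to\infty$, with $c_{n,0}/|c_n'|$ bounded. Put
\[w_n=u_n-u_n(x_0)+i\big(u_n^*-u_n^*(x_0)\big).\]
By the energy estimate, $w_n/|c_n'|$ converges weakly in $H^1(D)$ and locally uniformly to a quasiregular map. The real part of the limit has a nonconstant trace, so the limit does not vanish identically near $x_0$. Hence there are $\delta_n\to0$ with $\max_{|x-x_0|\leq\delta_n}|w_n|=1$. The maps $\tilde w_n(x)=w_n(x_0+\delta_nx)$ then converge locally uniformly to a quasiconformal homeomorphism $\tilde w$ of the plane.

The function $\tilde u_n=\re\tilde w_n$ solves \eqref{cond} for the flux
\[\delta_nA\big(x_0+\delta_nx,\ u_n(x_0)+t,\ p/\delta_n\big),\]
which satisfies \eqref{struct} with the same $\lambda$. So $g_n=\pl_z\tilde u_n$, where $z=x_1+ix_2$, is bounded on $\{|x|<2\}$. Writing the equation in nondivergence form, we find there
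\[|\pl_{\bar z}g_n|\leq k|\pl_zg_n|+C|g_n|,\]
with $k<1$ and $C$ independent of $n$. By the similarity principle \cite{AIM}, $g_n=e^{s_n}\tilde g_n$, with $s_n$ uniformly bounded and $\tilde g_n$ quasiregular with uniformly bounded distortion. The $\tilde g_n$ are bounded and have no zeros, and $\tilde g_n(0)=O(\delta_n)$. By Hurwitz's theorem they tend to $0$ locally uniformly. Thus $\re\tilde w$ is constant on a disc, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{global}}
Take the family $u^c$ for $A_1$. Put $u_1^c=u^c|_{\bar\Omega}$ and $f_c=u^c|_{\pl\Omega}$, and let $u_2^c$ be the solution for $A_2$ in $\Omega$ with boundary value $f_c$. By Lemma \ref{complete}, $(c,x)\mapsto j^1u_1^c(x)$ is a diffeomorphism from $\rr^3\x\bar\Omega$ onto $J^1\bar\Omega$. We can therefore define $\Psi$ on all of $J^1\bar\Omega$ by
\[\Psi(j^1u_1^c(x))=j^1u_2^c(\phi_{f_c}(x)).\]
By \eqref{formula}, near each surface $j^1u_1^c(\bar\Omega)$ this map coincides with the contact diffeomorphism given by Theorem \ref{main}. Write $\Psi(x,t,p)=(y,\tau,q)$.

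\begin{lemma}\label{liouville}
The function $y$ does not depend on $p$.
\end{lemma}
\begin{proof}
Fix a point $j^1u_1^c(x)$. On the contact hyperplanes at this point and at its image, use the linear coordinates $(\dot x,\xi)$ and $(\dot y,\eta)$, where
\[\xi=\dot p-(\nabla^2u_1^c)\dot x,\qquad\eta=\dot q-(\nabla^2u_2^c)\dot y.\]
The map $d\Psi$ multiplies the symplectic form by a number $m>0$ and sends $\{\xi=0\}$ to $\{\eta=0\}$. It therefore has the form
\[\dot y=P(\dot x+B\xi),\qquad\eta=mP^{-T}\xi,\]
where $P=d\phi_{f_c}(x)$ has positive determinant and $B$ is symmetric. In particular $\pl y/\pl p=PB$.

Let $\sigma_1,\sigma_2$ be the symmetric parts of $\pl_pA_1,\pl_pA_2$ at the two points. We may assume $\sigma_1=\sigma_2={\rm Id}$, after orientation preserving linear changes of the variables $x$ and $y$ whose distortion is bounded in terms of $\lambda$. For $X$ symmetric, the plane $\xi=X\dot x$ represents the $2$-jet with Hessian $\nabla^2u_1^c+X$. Since the equation is quasilinear, this jet satisfies it if and only if $\tr X=0$. For small $X$, the image of this plane is
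\[\eta=mP^{-T}X({\rm Id}+BX)^{-1}P^{-1}\dot y,\]
and the second equation is also quasilinear. By Theorem \ref{main}, for all small trace free $X$,
\[0=\tr\big((P^TP)^{-1}X({\rm Id}+BX)^{-1}\big)=\tr\big((P^TP)^{-1}(X-XBX)\big)+O(|X|^3).\]
The linear term shows that $P$ is conformal. The quadratic term then gives $\tr(BX^2)=0$. For a trace free symmetric $2\x2$ matrix $X$, the square $X^2$ is a multiple of the identity, so $\tr B=0$. Hence $PB$ is zero or anticonformal.

Returning to the original coordinates, we have proved that $|\pl y/\pl p|^2\leq-K'\det(\pl y/\pl p)$ everywhere, with $K'$ depending only on $\lambda$. For fixed $(x,t)$, the map $p\mapsto y$ is thus, up to a reflection, a quasiregular map from the whole plane into the bounded set $\bar\Omega$. By Liouville's theorem it is constant.
\end{proof}

We now have $y=y(x,t)$. The identity $d\tau-q\cdot dy=m(dt-p\cdot dx)$ then gives $\tau=\tau(x,t)$. For $c=(t,0)$ both solutions equal the constant $t$, so $\tau=t$. Each map $\phi_{f_c}(x)=y(x,u_1^c(x))$ is a diffeomorphism. By Lemma \ref{complete}, it follows that
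\[\det(\pl_xy+\pl_ty\otimes p)\neq0\qquad\textrm{for all }p\in\rr^2.\]
This determinant is affine in $p$, so it is constant in $p$, which forces $\pl_ty=0$. Thus $y=\phi(x)$, for a diffeomorphism $\phi$ equal to the identity on $\pl\Omega$.

Replace $A_2$ by $(\phi^{-1})_*A_2$. By \eqref{leaves}, we then have $u_1^f=u_2^f$ for $f$ near any $f_c$. The linearized operators $L_1,L_2$ at $u_1^c$ have the same solutions, so $L_2=\mu L_1$ for a smooth function $\mu$, by Lemma \ref{jets}. The linearized fluxes through $\pl\Omega$ also agree. By the same lemma,
\begin{equation}\label{bdry}
\nu^T\pl_pA_1=\nu^T\pl_pA_2\qquad\textrm{on }\pl\Omega,
\end{equation}
and so $\mu=1$ on $\pl\Omega$. Since both operators have the form \eqref{lincond}, $L_1^t\mu=L_2^t1=0$. The maximum principle gives $\mu\equiv1$.

As $c$ is arbitrary, $\pl_p(A_2-A_1)$ is antisymmetric on all of $\bar\Omega\x\rr\x\rr^2$. Together with $A_j(x,t,0)=0$, this implies $A_2-A_1=\kappa(x,t)p^\perp$ for a function $\kappa$. Subtracting the two equations satisfied by $u_1^c$ gives $\nabla_x\kappa\cdot(\nabla u_1^c)^\perp=0$. Hence $\nabla_x\kappa=0$ by Lemma \ref{complete}. Finally \eqref{bdry} gives $\kappa=0$ on $\pl\Omega$, and so $A_1=A_2$.\qed

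\subsection{Proof of Theorem \ref{counter}}
On a bounded set of gradients, Liouville's theorem is not available, and we can take $B\neq0$. Choose $R'$ such that harmonic functions with $\|u|_{\pl\Omega}\|_{C^3}\leq R$ satisfy $\|u\|_{C^2(\bar\Omega)}\leq R'$. Let $H,H^*\in C_0^\infty(\rr^2)$ be equal to $p_1^2-p_2^2$ and $2p_1p_2$, respectively, for $|p|\leq R'+1$. Let $\chi\in C_0^\infty(\Omega)$ be nonzero and small in $C^2$. Define $A_2(y,q)$ by
\begin{equation}\label{example}
A_2\big(y,\ p+H(p)\nabla\chi(y)\big)=p+H^*(p)\,(\nabla\chi(y))^\perp.
\end{equation}
For $\chi$ small enough, $A_2$ is well defined and smooth, and it satisfies \eqref{struct}. It equals $q$ for $y$ near $\pl\Omega$.

Let $u$ be harmonic with $\|u\|_{C^2}\leq R'$, and write $p=\nabla u(x)$. For $\chi$ small, uniformly in $u$, the relation
\[x=y+\chi(y)\nabla H(p)\]
defines a diffeomorphism $x\mapsto y$ of $\bar\Omega$, equal to the identity near $\pl\Omega$. Set $\tilde u(y)=u(x)-\chi(y)H(p)$. Using $\nabla H=(2p_1,-2p_2)$, we compute
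\begin{align*}
p\cdot dx&=p\cdot dy+H\,d\chi+d(\chi H),\\
p_1dx_2-p_2dx_1&=p_1dy_2-p_2dy_1-H^*d\chi-d(\chi H^*).
\end{align*}
The first identity says that $\nabla\tilde u=p+H(p)\nabla\chi$. The left side of the second is closed, because $u$ is harmonic. Hence $p_1dy_2-p_2dy_1-H^*d\chi$ is closed, and by \eqref{example} this means that $\dv A_2(y,\nabla\tilde u)=0$. Since $\tilde u=u$ near $\pl\Omega$, the two Dirichlet-to-Neumann maps agree at $u|_{\pl\Omega}$.

On the other hand,
\[A_2(y,q)=q-H(q)\nabla\chi+H^*(q)(\nabla\chi)^\perp+O(|q|^3).\]
Where $\nabla\chi\neq0$, this is not linear in $q$ near $q=0$, whereas every $\phi_*A_1$ is linear in $q$.\qed

\end{document}
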